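\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{defprop}[theorem]{Definition-Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\K}{\mathbf{k}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
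\newcommand{\LP}{\mathbf{Pr}}
\newcommand{\BrTens}{\mathbf{BrTens}}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\Fin}{\mathrm{Fin}_*}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SkF}{\underline{\operatorname{Sk}}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\SkCat}{SkCat}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mfld}{Mfld}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Skein theory and Crane--Yetter theory\\ are fully extended}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct fully extended oriented topological field theories valued in the Morita 4-category of braided tensor categories, without using the cobordism hypothesis. Every ribbon category with enough compact projectives gives a 3-dimensional theory, whose values on 3-manifolds are skein modules. For ribbon fusion categories in characteristic zero, and for modular categories which need not be semisimple, it extends to the 4-dimensional Crane--Yetter theory. In the fusion case there is also a fully extended boundary condition, which for a modular category gives the Witten--Reshetikhin--Turaev invariants. Through the cobordism hypothesis, this proves the conjectures of Brochier, Jordan and Snyder on $\SO(3)$- and $\SO(4)$-homotopy fixed points and on the values of their field theories. Using the inductive form of the cobordism hypothesis, we also classify the orientation structures over a given balancing, and lift the 3-dimensional theory to derived categories.
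\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper constructs and computes the oriented local topological field theories (TFTs) attached to ribbon categories. A \emph{local}, or fully extended, $n$-dimensional TFT is a symmetric monoidal functor out of the $(\infty,n)$-category of bordisms. We write $\Bord_n$ for the oriented version of that category. The target will be the Morita 4-category $\BrTens$ of locally presentable braided tensor categories over a field $\K$.

Brochier, Jordan and Snyder \cite{BJS} proved that rigid braided tensor categories with enough compact projectives are 3-dualizable in $\BrTens$, and that braided fusion categories in characteristic zero are 4-dualizable. The cobordism hypothesis \cite{BD,Lu} turns these results into TFTs. Those TFTs are defined only on framed manifolds, and the argument does not identify their values in dimensions 3 and 4. The intended applications, to quantum character varieties and to knot complements, need orientations and explicit values. Accordingly, \cite[\S1.5]{BJS} makes the following predictions.
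\begin{enumerate}
\item A ribbon structure gives an $\SO(3)$-homotopy fixed point, hence an oriented theory.
\item In the semisimple case, this theory assigns skein modules to 3-manifolds.
\item A ribbon fusion category is an $\SO(4)$-homotopy fixed point, and its theory gives the Crane--Yetter--Kauffman invariant \cite{CKY}.
\item As proposed by Walker and by Freed--Teleman, the theory of a modular category has a boundary condition giving the Witten--Reshetikhin--Turaev invariant.
\end{enumerate}
We prove all four, and remove the semisimplicity assumption from the second. We build the functors directly, so the cobordism hypothesis is needed only to compare them with the theories of \cite{BJS}.

\subsection{Ribbon categories}

A tensor category is \emph{cp-rigid} if it is generated under colimits by compact projective objects, and these have left and right duals \cite{BJS}. A \emph{balancing} on a braided tensor category is a natural automorphism $\theta$ of the identity with $\theta_{X\ot Y}=\sigma_{Y,X}\sigma_{X,Y}(\theta_X\ot\theta_Y)$.

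\begin{definition}[\cite{BH}]
A \emph{cp-ribbon} category is a cp-rigid balanced braided tensor category in which $\theta_{X^*}=(\theta_X)^*$ for every dualizable $X$.
\end{definition}

Examples are the free cocompletion of any small linear ribbon category, the ind-completion of any finite ribbon category, and the representations of a quantum group, at generic $q$ or at a root of unity. When the unit is not compact projective, ``skein module'' will mean the admissible skein module of \cite{CGP}. Otherwise it has its usual meaning.

\subsection{Main results}

The three theorems of this subsection do not use the cobordism hypothesis.

\begin{theorem}\label{thm:three}
For every cp-ribbon category $\cA$ there is a symmetric monoidal functor
\[ Z_\cA:\Bord_3\longrightarrow\BrTens \]
which sends:
\begin{itemize}
\item the point to $\cA$,
\item a surface $\Sigma$ to the factorization homology $\int_\Sigma\cA$, that is, to presheaves on the skein category of $\Sigma$,
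\item a 3-dimensional bordism $W$, possibly with corners, to the functor given on objects $X,Y$ of the skein categories by
\[ \Hom\bigl(Y,Z_\cA(W)(X)\bigr)=\Sk(W;Y,X). \]
\end{itemize}
These identifications respect diffeomorphisms and gluing. In particular $Z_\cA(M)=\Sk(M)$ for a closed 3-manifold $M$.
\end{theorem}

For the next two statements let $\K$ be algebraically closed. The \emph{chromatic compact} categories of \cite{CGHP} are a class of finite ribbon categories. It contains every modular category, semisimple or not. It also contains every ribbon fusion category of nonzero global dimension, and so every ribbon fusion category in characteristic zero. We identify a finite category with its ind-completion.

\begin{theorem}\label{thm:four}
Let $\cA$ be chromatic compact, and fix a nonzero modified trace on its projectives; in the fusion case one may take the categorical trace. Then $Z_\cA$ extends to a symmetric monoidal functor $\Bord_4\to\BrTens$. On closed 3-manifolds and the bordisms between them this is the TFT of \cite{CGHP}, which in the fusion case is Crane--Yetter--Kauffman theory.
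\end{theorem}

\begin{theorem}\label{thm:boundary}
If $\cA$ is a ribbon fusion category of nonzero global dimension, this functor extends further to the 4-category $\Bord_4^\partial$ of bordisms with free boundary. Suppose that $\cA$ is modular, and scale the trace so that $Z_\cA(S^4)=1$. Then the value on a 4-manifold $V$ with free boundary $M$ is the Witten--Reshetikhin--Turaev invariant of the pair $(M,V)$.
\end{theorem}

\subsection{Applications to homotopy fixed points}

The cobordism hypothesis \cite[Theorems 2.4.6 and 2.4.26]{Lu} identifies framed local TFTs with fully dualizable objects, and oriented ones with $\SO(n)$-homotopy fixed points among these. We refer to this statement as (CH). Both the $\SO(n)$-actions and the framed theories of \cite{BJS} are defined by means of it. Theorems \ref{thm:three} and \ref{thm:four} therefore give at once:

\begin{corollary}
Assume \textup{(CH)}.
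\begin{enumerate}
\item Every cp-ribbon category is canonically an $\SO(3)$-homotopy fixed point in $\BrTens$.
\item Every ribbon fusion category over an algebraically closed field of characteristic zero is canonically an $\SO(4)$-homotopy fixed point. So is every non-semisimple modular category with a chosen modified trace.
\item The framed theories attached to these categories in \cite{BJS,BJSS} are obtained from $Z_\cA$ by forgetting the framing. Hence they compute skein modules and Crane--Yetter invariants.
\end{enumerate}
\end{corollary}

In particular, the quantum character theory of \cite{BBJ} extends to oriented 3-manifolds, and the object it attaches to a knot complement is the relative skein module of that complement.

Lurie deduces (CH) from an inductive statement \cite[Theorem 3.1.8]{Lu}, which we recall in Section \ref{sec:class} and call (CH$'$). It allows us to find all the other orientation structures. For a cp-rigid balanced category, let $\theta'$ be the natural automorphism of the identity with $\theta'_{P^*}=(\theta_P)^*$ for compact projective $P$.

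\begin{theorem}\label{thm:class}
Assume \textup{(CH$'$)}, and let $(\cA,\theta)$ be a cp-rigid balanced braided tensor category.
\begin{enumerate}
\item The $\SO(3)$-fixed point structures on $\cA$ refining the $\SO(2)$-structure given by $\theta$ form a space equivalent to the groupoid of invertible objects $L\in\cA$ such that
\[ \theta'_{L\ot X}=\id_L\ot\theta_X\qquad\text{for all }X\in\cA. \]
The unit object has this property if and only if $\cA$ is cp-ribbon, and it then corresponds to $Z_\cA$. In that case the solutions are the invertible objects of the M\"uger center with trivial twist.
\item If $\cA$ is cp-ribbon and 4-dualizable, the extensions of $Z_\cA$ to $\Bord_4$ form a discrete space, the set of non-degenerate modified traces on the compact projectives.
\end{enumerate}
\end{theorem}

Geometric representation theory calls for a derived version of the quantum character theory. It exists, and it requires no further data.

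\begin{theorem}\label{thm:derived}
Assume \textup{(CH$'$)}, and let $\cA$ be cp-ribbon. There is an oriented local 3-dimensional TFT $Z^{\mathrm{der}}_\cA$, valued in the Morita category of $E_2$-algebras in presentable dg categories, which sends the point to the derived category $D(\cA)$. For a closed 3-manifold $M$, the complex $Z^{\mathrm{der}}_\cA(M)$ lies in non-negative homological degrees, carries a homotopy coherent action of $\Diff^+(M)$, and has $H_0=\Sk(M)$.
\end{theorem}

\begin{remark}
The proofs of (CH) and (CH$'$) in \cite{Lu} are detailed sketches. This is why we name them as hypotheses wherever they are used.
\end{remark}

\subsection{Summary of known results}

That skein theory should be local, and should contain both the Crane--Yetter and the Witten--Reshetikhin--Turaev theory, is an idea of Walker \cite{Wa}. It was developed in a different axiomatic setting by Morrison and Walker \cite{MoW}. A version in the language of Morita categories was conjectured by Johnson-Freyd \cite[Conjecture 9.10]{JF}.

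Two ranges of dimensions were already available. In dimensions 0 to 2, Scheimbauer \cite{Sch} made factorization homology into a local TFT. Cooke \cite{Co} and Brown--Ha\"ioun \cite{BH} identified its values on surfaces with skein categories. In dimensions 2 to 4, Ha\"ioun \cite{Hai} constructed once-extended skein and Crane--Yetter theories, building on \cite{CGHP}, together with their boundary condition. We use the results of \cite{BH,Hai} in an essential way. As Brown and Ha\"ioun point out, the orientability of ribbon categories remained open, and even the semisimple Crane--Yetter theory had no definition as a fully extended TFT.

There are two obstacles to joining the two ranges. The first is the target. Scheimbauer's functor lands in a \emph{pointed} Morita category, in which no nontrivial theory extends to dimension 3, whereas $\BrTens$ is defined in Haugseng's unpointed model \cite{Hau}. The difficulty of passing from one to the other is discussed in \cite{SSS}, where a comparison is announced. We avoid it by constructing the factorization homology theory directly in Haugseng's model, in every dimension (Theorem \ref{thm:fh}). The second obstacle is the coherence of gluing in three or four directions at once. We reduce this to the contractibility of a covering space.

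Further dualizability results appear in \cite{BJSS,De,BV,SSS}; they concern framed theories. Freed, Scheimbauer and Teleman \cite{FST} use the cobordism hypothesis to study orientations for fusion categories and Reshetikhin--Turaev theories, in a 3-categorical target. The objects $L$ in Theorem \ref{thm:class} are a form of ribbon Grothendieck--Verdier duality, which M\"uller and Woike \cite{MuW} showed to classify cyclic structures on framed $E_2$-algebras. Derived skein modules have been studied in \cite{MoW,Bai}; we do not compare those with Theorem \ref{thm:derived}.

\subsection{Outline}

Section \ref{sec:prelim} recalls skein theory and the models we use for bordism and Morita categories. Sections \ref{sec:two}, \ref{sec:three} and \ref{sec:four} build the theory in dimensions 2, 3 and 4 respectively. Section \ref{sec:class} proves Theorem \ref{thm:class}, and Section \ref{sec:derived} proves Theorem \ref{thm:derived}.

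\section{Preliminaries}\label{sec:prelim}

All manifolds are smooth and oriented. We write $\LP$ for the 2-category of locally presentable $\K$-linear categories and cocontinuous functors, with the Deligne--Kelly product $\bt$. We write $\Mfld_n$ for the symmetric monoidal $\infty$-category of interiors of compact $n$-manifolds and oriented embeddings. A compact surface is regarded as an object of $\Mfld_2$ through its interior.

\subsection{Skein modules and skein categories}

Let $\cA$ be cp-ribbon and let $\cP$ be its subcategory of compact projectives. Then $\cA=\Fun(\cP^{op},\Vect)$, and $\cP$ is a tensor ideal, closed under duals, in the ribbon category of dualizable objects.

A \emph{labelling} of a surface is a finite set of signed framed points colored by objects of $\cP$. It is \emph{admissible} if it meets every component. Let $W$ be a compact 3-manifold and $X$ a labelling of $\partial W$. The skein module $\Sk(W;X)$ is spanned by the $\cP$-colored ribbon graphs which end on $X$ and meet every component of $W$. The relations are isotopy and the Reshetikhin--Turaev relations in balls whose boundary meets the graph \cite{CGP,BH}.

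The skein category $\SkCat(\Sigma)$ has admissible labellings as objects, and
\[ \Hom(Y,X)=\Sk(\Sigma\times[0,1];Y,X), \]
with $X$ on $\Sigma\times\{0\}$ and $Y$ on $\Sigma\times\{1\}$. We fix orientation conventions so that the disk gives back $\cP$ with its braiding. Put
\[ F(\Sigma)=\Fun(\SkCat(\Sigma)^{op},\Vect). \]

\begin{theorem}[\cite{BH}; see also \cite{RST} for (1)]\label{thm:BH}\leavevmode
\begin{enumerate}
\item Let $W$ be glued from $W_1$ and $W_2$ along a compact surface $\Sigma$, possibly with boundary. Then union of graphs is an isomorphism
\[ \int^{Y\in\SkCat(\Sigma)}\Sk(W_2;X_2,Y)\ot\Sk(W_1;Y,X_1)\xrightarrow{\ \sim\ }\Sk(W;X_2,X_1). \]
\item The assignment $F$ is a symmetric monoidal functor $\Mfld_2\to\LP$, equivalent to $\int_{(-)}\cA$. An embedding $\pi:\Sigma'\to\Sigma$ acts by $\pi_*X=\Sk(\Sigma\times[0,1];-,\pi X)$, the composition constraint is given by \textup{(1)}, and an isotopy acts by the traces of the labelled points.
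\end{enumerate}
\end{theorem}

\subsection{Bordism categories}\label{sec:bord}

We use the model of Calaque and Scheimbauer \cite{CS}. Put $\DD_n=\Fin\times(\Delta^{op})^n$, and call its morphisms \emph{operators}. An object $a=(\langle m\rangle,[k_1],\dots,[k_n])$ is to be pictured as $m$ rectangular grids. Its \emph{cells} are the tuples $(s,p_1,\dots,p_n)$ with $1\le s\le m$ and $1\le p_i\le k_i$. An operator discards some cells and merges others, so the set of cells defines a functor $|-|:\DD_n\to\Fin$. An operator is \emph{$\Delta$-inert} if each of its $n$ simplicial components is the inclusion of a subinterval. No condition is put on its first component.

There is a functor $B^n$ from $\DD_n$ to spaces. A point of $B^n_a$ consists of:
\begin{itemize}
\item for each $i$, intervals $I^i_0\le\dots\le I^i_{k_i}$ with nonempty interior, ordered by both endpoints, which together span an open box $Q\subset\RR^n$;
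\item disjoint $n$-dimensional submanifolds $M_1,\dots,M_m$ of $\RR^\infty\times Q$, such that the projection $f=(f_1,\dots,f_n)$ to $Q$ is proper, and
\begin{equation}\label{eq:sub}
(f_i,\dots,f_n)\text{ is a submersion at every }x\text{ with }f_i(x)\in I^i_0\cup\dots\cup I^i_{k_i}.
\end{equation}
\end{itemize}
A $q$-simplex gives a smooth family of such data over the extended simplex $\Delta^q\cong\RR^q$. Operators act by deleting or repeating intervals, and by deleting or uniting the $M_s$. This is a symmetric monoidal $n$-fold Segal space, and $\Bord_n$ is its completion. Slicing at the midpoint of $I^n_0$ identifies $B^n_{a,0}$ with $B^{n-1}_a$ for $a\in\DD_{n-1}$.

\subsection{Morita categories}

Let $\cS$ be a symmetric monoidal $\infty$-category with sifted colimits, preserved by the tensor product in each variable. Let $\cS^\ot\to\Fin$ be the associated cocartesian fibration. We recall Haugseng's construction \cite{Hau}.

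For $K=([k_1],\dots,[k_n])$, a \emph{$K$-algebra} in $\cS$ is a functor $(\Delta^n_{/K})^{op}\to\cS^\ot$ over $\Fin$ which preserves inert morphisms. It assigns an object to each rectangle in the grid $K$, where rectangles of width zero are allowed, and a multiplication map to each subdivision of a rectangle. It is \emph{composite} if its value on each rectangle is the relative tensor product of its values on the cells of that rectangle, computed by the bar construction. Write $C(\cS)_{\langle m\rangle,K}$ for the space of composite $K$-algebras in $\cS^m$.

The Morita category $\Alg_n(\cS)$ is the completion of the $n$-fold Segal space underlying $C(\cS)$. Passing to the underlying $n$-fold Segal space is a right adjoint \cite{Hau2}. So any map of $\DD_n$-diagrams $B^n\to C(\cS)$ defines a symmetric monoidal functor $\Bord_n\to\Alg_n(\cS)$.

The 4-category $\BrTens$ is obtained in the same way from the $\DD_4$-diagram
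\[ C_{a,l,r}=C\bigl(\LP^{\Theta_{l,r}}\bigr)_a,\qquad a\in\DD_2, \]
see \cite{JFS,BJS}. Here $\Theta_{l,r}$ is the 2-category with objects $0,\dots,l$ freely generated by $\Hom(j-1,j)=[r]$, and $\LP^{\Theta_{l,r}}$ consists of pseudofunctors and pseudonatural transformations. Thus a point of $C_{a,l}:=C_{a,l,0}$ is a chain of $l$ morphisms of composite algebras in $\LP$. A \emph{morphism} of algebras consists of a functor for each rectangle, together with isomorphisms commuting these functors past the multiplication maps; the isomorphisms must be transitive under further subdivision. The index $r$ records chains of \emph{2-morphisms}, which are natural transformations, one for each rectangle, that respect these isomorphisms.

For a diagram of spaces $B$, let $\El(B)$ be its $\infty$-category of elements, that is, the associated left fibration.

\begin{lemma}\label{lem:lax}
Let $B$ be a $\DD_n$-diagram of spaces. Let $G:\El(B)\to\cS^\ot$ be a functor over $|-|$ which sends all morphisms over $\Delta$-inert operators to cocartesian morphisms. Then each $b\in B_{\langle m\rangle,K}$ determines a $K$-algebra in $\cS^m$. If all of these are composite, they form a map $B\to C(\cS)$.
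\end{lemma}

\begin{proof}
First fix $m$. The functor $\El$ preserves colimits, and sends the presheaf represented by $K$ to $(\Delta^n_{/K})^{op}$. Hence a map from $B_{\langle m\rangle}$ to the presheaf of all $K$-algebras in $\cS^m$ is the same as a functor $\El(B_{\langle m\rangle})\to(\cS^m)^\ot$ over $\Fin$ which preserves inert morphisms. By unstraightening, a family of such functors natural in $\langle m\rangle$ is the same as a single functor $G$ which also sends the morphisms in the $\Fin$-direction to cocartesian ones. Finally, the composite algebras form a union of components.
\end{proof}

\section{Factorization homology in Haugseng's model}\label{sec:two}

This section is the analogue, for the unpointed Morita category, of Scheimbauer's theorem \cite{Sch}; the statement was first sketched in \cite[\S4.1]{Lu}. We need only $n=2$, but the proof is the same for every $n$.

\begin{definition}
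A \emph{window} for $b\in B^n_a$ is a choice, for each $i$, of open intervals $J^i_1<\dots<J^i_{k_i}$ with disjoint closures, such that $J^i_p$ begins in the interior of $I^i_{p-1}$ and ends in the interior of $I^i_p$. The \emph{piece} of $b$ at the cell $(s,p_1,\dots,p_n)$ is
\[ M_s\cap f^{-1}\bigl(J^1_{p_1}\times\dots\times J^n_{p_n}\bigr). \]
For an operator $\alpha$, windows $J$ for $b$ and $J'$ for $\alpha b$ are \emph{nested} if $J^i_p\subset J'^{\,i}_{p'}$ whenever $\alpha$ merges $p$ into $p'$ in direction $i$.
\end{definition}

By \eqref{eq:sub}, the map $f$ is transverse to all faces of a window. So each piece is the interior of a compact manifold with corners. By Ehresmann's theorem, the pieces of a smooth family form fiber bundles.

\begin{lemma}\label{lem:convex}
Fix $b\in B^n_{a_0}$ and a chain of operators $a_0\to\dots\to a_r$. The nested sequences of windows along this chain form a convex set. It contains a point at which all the defining inequalities are strict.
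\end{lemma}

\begin{proof}
The conditions are linear inequalities on endpoints, which gives convexity. For existence we treat each direction separately. The midpoints of the $I_p$ increase weakly, so a small perturbation gives interior points $x_p\in I_p$ with $x_0<\dots<x_k$. Shrinking the intervals $(x_{p-1},x_p)$ slightly gives a window.

Now let $J$ be a window and $\alpha:[k']\to[k]$ a monotone map. If $\alpha(p'-1)<\alpha(p')$, let $J'_{p'}$ be a slight enlargement of the convex hull of the intervals merged into $p'$. If $\alpha(p'-1)=\alpha(p')=p$, let $J'_{p'}$ be a short interval in the gap between $J_p$ and $J_{p+1}$, placing several such intervals in order when necessary. This gap lies in $I_p$; for $p=0$ or $p=k$ we use the adjacent part of $I_p$. Now induct along the chain.
\end{proof}

\begin{theorem}\label{thm:fh}
Let $A$ be an oriented $n$-disk algebra in $\cS$. There is a map $Z_0:B^n\to C(\cS)$, and hence a symmetric monoidal functor $\Bord_n\to\Alg_n(\cS)$, which sends each cell to the factorization homology of its piece. The multiplication maps are induced by the inclusions of pieces for nested windows. In particular the point is sent to $A$.
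\end{theorem}

\begin{proof}
For each $q$ define an ordinary category $\cW_q$. An object is a $q$-simplex $b$ of some $B^n_a$ with a smooth family of windows $J$. A morphism $(b,J)\to(\alpha b,J')$ is an operator $\alpha$ for which $J$ and $J'$ are nested. Let $\Mfld_n(\Delta^q)$ be the ordinary category of bundles over $\Delta^q$ with fiber in $\Mfld_n$, and fiberwise embeddings. Forgetting windows, and taking pieces, are functors
\[ \El\bigl((B^n)_q\bigr)\longleftarrow\cW_q\longrightarrow\Mfld_n(\Delta^q)^\ot \]
over $\Fin$, compatible with the simplicial structure in $q$.

Take colimits over $q$ in $\infty$-categories. On the left we obtain $\El(B^n)$. Bundles over $\Delta^q$ are trivial, so $\Mfld_n(\Delta^q)^\ot$ is equivalent to the category of $q$-simplices of the simplicial category $\Mfld_n^\ot$. On the right we therefore obtain $\Mfld_n^\ot$. Let $\cW$ be the middle colimit.

We claim that $\cW\to\El(B^n)$ is an equivalence. It suffices to show, for each $r$, that the map on $r$-simplices of the nerves is a homotopy equivalence of simplicial sets in the variable $q$. This map is a disjoint union, over chains $a_0\to\dots\to a_r$, of the maps which forget a nested sequence of windows. Strict inequalities are open conditions. So by Lemma \ref{lem:convex} and a partition of unity, we can choose a nested sequence depending smoothly on the endpoints of the $I^i_p$. This gives a section. Linear interpolation of endpoints, composed with a smooth cutoff $\RR\to[0,1]$, gives a homotopy from the identity to this section. The claim follows.

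We thus have a functor
\[ G:\El(B^n)\simeq\cW\longrightarrow\Mfld_n^\ot\xrightarrow{\ \int A\ }\cS^\ot. \]
Over a $\Delta$-inert operator we may take $J'$ to be the restriction of $J$. The new pieces are then disjoint unions of old ones, so the resulting morphism is cocartesian.

It remains to check that the algebras are composite. Consider the piece of a rectangle, and a grid line $p$ in direction $i$ which crosses it. Over a short interval in $I^i_p$, the map $f_i$ is a proper submersion on every stratum of the closed piece, by \eqref{eq:sub}. So that part of the piece is a product $Y\times\RR$, and the piece is a collar-gluing of the pieces of the two smaller rectangles. The bar construction for this subdivision is the one given by parallel copies of $Y\times\RR$ in the collar. By excision \cite[Lemma 3.18]{AF}, its realization is the factorization homology of the whole piece. Realizations commute with each other and with the tensor product, so we may repeat this for every grid line. Lemma \ref{lem:lax} now applies.
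\end{proof}

From now on $Z_0$ is defined using the functor $F$ of Theorem \ref{thm:BH}. Any two windows are joined by a contractible space of paths. So the value of $Z_0$ on a cell is canonically $F$ of its piece for any window, and we may pass to nested windows whenever convenient.

\section{Ribbon categories give 3-dimensional theories}\label{sec:three}

We first collect the gluing isomorphisms of skein theory, and then assemble them into a map $B^3\to C$.

\subsection{Gluing isomorphisms}

In this subsection a \emph{bordism} $W:\Sigma_0\to\Sigma_1$ is any compact 3-manifold with corners, together with disjoint compact subsurfaces $\Sigma_0,\Sigma_1\subset\partial W$. It defines a cocontinuous functor
\[ \SkF(W):F(\Sigma_0)\to F(\Sigma_1),\qquad X\longmapsto\Sk(W;-,X). \]
A \emph{sub-bordism} of $W$ is a codimension zero submanifold $W'$, possibly empty, whose complement has closure of the form $S\times[0,1]$. We require that this product meet $\Sigma_j$ in $S\times\{j\}$, and meet $W'$ in a product $S'\times[0,1]$ with $S'\subset\partial S$. We write $\pi_j:W'\cap\Sigma_j\to\Sigma_j$ for the inclusions.

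\begin{defprop}\label{prop:glue}
There are isomorphisms
\begin{align*}
\gamma&:\SkF(W_l)\circ\dots\circ\SkF(W_1)\cong\SkF(W)&&\text{if $W$ is the composite of $W_1,\dots,W_l$},\\
\kappa&:\pi_{1*}\circ\bigl(\bt_c\SkF(W_c)\bigr)\cong\SkF(W)\circ\pi_{0*}&&\text{if $\textstyle\bigsqcup_cW_c$ is a sub-bordism of $W$}.
\end{align*}
For $l=0$ the first is the tautological isomorphism $\id\cong\SkF(\Sigma\times[0,1])$. Both are natural for diffeomorphisms. Moreover $\gamma$ is associative and unital, $\kappa$ is transitive, and $\gamma$ commutes with $\kappa$.
\end{defprop}

\begin{proof}
Skein modules take disjoint unions to tensor products, so $\bt_c\SkF(W_c)=\SkF(\bigsqcup W_c)$. Every functor that occurs in the statement is then a composite $\Phi$ of the following kind. Cut $W$ into layers, and choose an increasing sequence of sub-bordisms. Cross each layer by the skein functor of one of these sub-bordisms, pass from one sub-bordism to a larger one by a functor $\pi_*$, and end in $F(\Sigma_1)$.

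By Theorem \ref{thm:BH}, $\Phi(X)(Y)$ is the skein module of the manifold $R_\Phi$ obtained by stacking the chosen parts of the layers, with one cylinder for each $\pi_*$. Inserting these cylinders into $W$ as collars gives an embedding $R_\Phi\to W$, unique up to isotopy. It induces a map
\[ c_\Phi:\Phi(X)(Y)\longrightarrow\Sk(W;Y,\pi_0X). \]
We recover $W$ from $R_\Phi$ by adding the missing products $S\times[0,1]$, starting with the last layer. Each is attached along $(S\times\{1\})\cup(S'\times[0,1])$, and is a collar on that surface. Adding a collar to an unlabelled part of the boundary does not change a skein module. So $c_\Phi$ is an isomorphism.

Define $\gamma$ and $\kappa$ to be $c_{\Phi'}^{-1}c_\Phi$, where $\Phi$ and $\Phi'$ are the two sides. All the maps $c_\Phi$ are induced by inclusions. Hence composing such an isomorphism with further functors $\SkF$ or $\pi_*$ again gives an isomorphism of the same form. It follows that any composite of the $\gamma$'s and $\kappa$'s from $\Phi$ to $\Phi'$ equals $c_{\Phi'}^{-1}c_\Phi$, which proves all the identities at once.
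\end{proof}

A diffeomorphism $g:W\to W'$ gives an isomorphism $g_*\circ\SkF(W)\cong\SkF(W')\circ g_*$. Changing $g$ by an isotopy changes the image of a graph by adding the traces of its endpoints, and this is how isotopies act on $F$. Consequently, for a family of bordisms $W$ and a family of functors $u:F(\Sigma_0)\to F(\Sigma_1)$, the sets of isomorphisms $\SkF(W)\cong u$ form a local system on the parameter space.

\subsection{Skein structures}

The following observation removes the need to write down higher coherences.

\begin{lemma}\label{lem:rigid}
Let $E\to B$ be a map of diagrams of spaces, and let $T$ be a functor from the homotopy category of $\El(E)$ to sets. Suppose that for every point $b$ of $B$, the space of pairs $(e,s)$, with $e$ in the homotopy fiber over $b$ and $s\in T(e)$, is contractible. Then $E\to B$ has a section, together with a compatible choice of elements of $T$ along it.
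\end{lemma}

\begin{proof}
The functor $T$ classifies a left fibration over $\El(E)$, hence a map of diagrams $E'\to E$. By hypothesis the composite $E'\to B$ is an equivalence.
\end{proof}

For $a\in\DD_2$ and $[l]\in\Delta$, put
\[ E_{a,l}=B^3_{a,l}\times_{(C_{a,0})^{l+1}}C_{a,l}. \]
Here $B^3_{a,l}$ maps to $(C_{a,0})^{l+1}$ by applying $Z_0$ to its $l+1$ slices. A section of $E\to B^3$ is exactly an extension of $Z_0$ to a map $B^3\to C$. A point $e$ over $b$ is a chain of morphisms between the algebras which $Z_0$ attaches to the slices of $b$.

Call an operator $\phi:(a,[l])\to(\langle1\rangle,[1],[1],[1])$ a \emph{block}. Given a block, choose a window $J^1,J^2$ for $\phi b$ in the first two directions, and levels $x_0<x_1$ in the interiors of its two intervals $I^3_0,I^3_1$. We obtain a bordism
\[ W_\phi=f^{-1}\bigl(\overline{J^1}\times\overline{J^2}\times[x_0,x_1]\bigr):\Sigma_0\to\Sigma_1. \]
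The point $\phi e$ gives a functor $u_\phi:F(\Sigma_0)\to F(\Sigma_1)$. The choices form a convex set, so the set of isomorphisms $\SkF(W_\phi)\cong u_\phi$ does not depend on them.

A block can be subdivided in two ways.
\begin{enumerate}
\item[(a)] It may factor through some $(a',[1])$, by an operator which merges all cells of $a'$ into one. We allow $a'$ to have no cells. For strictly nested windows, the bordisms $W_c$ of these cells lie in $W_\phi$, and their complement lies over the intervals $I^1_p$ and $I^2_p$. There $f_3$ is a submersion on all strata, by \eqref{eq:sub}. So $\bigsqcup W_c$ is a sub-bordism. Since $e$ is a chain of morphisms of algebras, it provides an isomorphism $\pi_{1*}\circ(\bt_cu_c)\cong u_\phi\circ\pi_{0*}$.
\item[(b)] It may factor in the same way through $(\langle1\rangle,[1],[1],[l'])$, with $l'\ge0$. Then $W_\phi$ is a composite of $l'$ bordisms, or a product if $l'=0$. The point $e$ identifies $u_\phi$ with the composite of the corresponding $l'$ functors.
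\end{enumerate}

\begin{definition}
A \emph{skein structure} on $e$ is a family of isomorphisms $s_\phi:\SkF(W_\phi)\cong u_\phi$, one for each block, which carries $\kappa$ to the isomorphisms in (a) and $\gamma$ to those in (b).
\end{definition}

\subsection{Proof of Theorem \ref{thm:three}}

Let $T(e)$ be the set of skein structures on $e$. These sets form a local system on each $E_{a,l}$, because $\gamma$ and $\kappa$ are natural for diffeomorphisms. For an operator $\alpha$, the blocks and subdivisions of $\alpha e$ are among those of $e$. So the rule $(\alpha s)_\phi=s_{\phi\alpha}$ defines a map $T(e)\to T(\alpha e)$. This makes $T$ a functor on the homotopy category of $\El(E)$.

Fix $b$. The fiber of $E$ over $b$ is the ordinary groupoid of chains of morphisms between fixed algebras in $\LP$. The space of pairs $(e,s)$ is therefore the groupoid of such chains with a skein structure, and of isomorphisms which preserve it.

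This groupoid is nonempty. Indeed, take $u_\phi=\SkF(W_\phi)$, with structure isomorphisms $\kappa$ and $\gamma$, and take $s_\phi=\id$. Transitivity of $\kappa$ says that these are morphisms of algebras. The other identities of Definition-Proposition \ref{prop:glue} say that they form a chain with the specified composites.

Between two objects $(e,s)$ and $(e',s')$ there is exactly one isomorphism. Its components must be $s'_\phi s_\phi^{-1}$, and these respect the structure isomorphisms because $s$ and $s'$ do.

So the space of pairs is contractible. Lemma \ref{lem:rigid} gives a map $B^3\to C$ extending $Z_0$, and hence the functor $Z_\cA$. The accompanying skein structure identifies $Z_\cA(W)$ with $\SkF(W)$, compatibly with diffeomorphisms and with gluing in all three directions. \qed

\section{Extension to dimension four}\label{sec:four}

We show that any rule for 4-manifolds which is local along closed surfaces is automatically local all the way down to points.

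\subsection{Path integrals}

The name below follows Walker \cite{Wa}.

\begin{definition}
Consider 4-dimensional bordisms $V:W_0\Rightarrow W_1$, relative to the boundary, between compact 3-manifolds. A \emph{path integral} for $\cA$ assigns to each such $V$, and each admissible labelling $X$ of $\partial W_0$, a linear map $P(V):\Sk(W_0;X)\to\Sk(W_1;X)$, such that:
\begin{enumerate}
\item[(P1)] $P$ is invariant under diffeomorphisms.
\item[(P2)] $P$ respects composition and disjoint union, and $P(W\times[0,1])=\id$.
\item[(P3)] Let $N$ be a bordism from $\partial W_0$ to another closed surface. For graphs $\Gamma\subset W_0$ and $\Gamma'\subset N$ with matching admissible boundary labellings,
\[ P\bigl(V\cup(N\times[0,1])\bigr)(\Gamma\cup\Gamma')=P(V)(\Gamma)\cup\Gamma'. \]
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{Hai}]\label{thm:Hai}
Let $\cA$ be chromatic compact, with a nonzero modified trace. The skein categories of closed surfaces and the skein functors of 3-dimensional bordisms extend to a symmetric monoidal 2-functor on the bordism bicategory in dimensions $2,3,4$. On 4-dimensional handles it is given by the maps of \cite{CGHP}.
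\end{theorem}

Such a 2-functor gives a path integral. One regards $W_0$ and $W_1$ as 1-morphisms between $\partial W_0$ and the empty surface; then (P3) is the compatibility with horizontal composition. So Theorem \ref{thm:four} follows from the next proposition.

\subsection{Path integrals are fully extended}

\begin{proposition}\label{prop:path}
For every path integral $P$, the functor $Z_\cA$ extends to $\Bord_4$, with value $P(V)$ on each 4-dimensional bordism $V$.
\end{proposition}

\begin{proof}
Let $U_{a,l,r}$ be the $(r+1)$-fold fiber power of $C_{a,l,0}$ over $(C_{a,0,0})^{l+1}$. Both $B^4_{a,0,r}$ and $C_{a,0,r}$ are constant in $r$. So $C$ maps to $U$, and $Z_\cA$ gives a map $B^4\to U$. We must lift the latter to $C$.

The fibers of $C\to U$ are \emph{sets}, namely sets of chains of 2-morphisms between given morphisms of algebras. A lift is therefore a choice of one element in each fiber, invariant under paths and under operators. In other words, we need a natural transformation $\SkF(W_0)\to\SkF(W_1)$ for each 4-dimensional block $V:W_0\Rightarrow W_1$. These transformations must be locally constant in families, functorial in the fourth direction, and compatible with $\gamma$ and $\kappa$.

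By \eqref{eq:sub}, $V$ is a product in the fourth direction over the intervals $I^i_p$ with $i\le 3$, and the trivialization is a contractible choice. So, after smoothing corners, $V$ is a bordism relative to $\partial W_0$. The closed surface $\partial W_0$ is the union of $\Sigma_0$, $\Sigma_1$ and $\partial\Sigma_0\times[0,1]$. Admissible labellings $X$ of $\Sigma_0$ and $Y$ of $\Sigma_1$ thus give an admissible labelling of $\partial W_0$, and we take
\[ P(V):\Sk(W_0;Y,X)\to\Sk(W_1;Y,X). \]
This is natural in $X$ and $Y$, by (P3) with $N$ a cylinder. It is locally constant by (P1) and Ehresmann's theorem, and it is functorial by (P2).

For $\gamma$ and $\kappa$, it suffices to show that $P$ commutes with the maps $c_\Phi$ from the proof of Definition-Proposition \ref{prop:glue}. Note that $P(V)$ is defined on their target. Indeed, $f_2$ has a critical point on each closed component of $\Sigma_0$, so such a component meets the smaller pieces, and $(Y,\pi_0X)$ is admissible on $\partial W_0$. After inserting collars, the bordisms which occur in $\Phi$ lie disjointly in the interior of $W_0$. If $N$ is their complement, then $V$ is the union of their 4-dimensional blocks with $N\times[0,1]$. The map $c_\Phi$ takes graphs in these bordisms to their union with a graph in $N$. The required identity is therefore (P3), applied to a disjoint union.
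\end{proof}

\subsection{The boundary condition}

To define $\Bord_4^\partial$, allow the manifolds $M_s$ of Section \ref{sec:bord} to have boundary, and impose \eqref{eq:sub} also on the restriction of $f$ to $\partial M_s$. We call this boundary \emph{free}. A functor on $\Bord^\partial_4$ is a TFT with a boundary condition in the geometric sense of \cite[\S4.3]{Lu}.

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Remove the free boundary from each piece. Sections \ref{sec:two} and \ref{sec:three} then apply without change. They use \eqref{eq:sub} only to see that pieces form bundles and that the regions over the intervals are products, and Definition-Proposition \ref{prop:glue} already allows arbitrary unlabelled boundary.

Now let $V:W_0\Rightarrow W_1$ be a 4-dimensional block with free boundary $M$. We may regard $V$ as a bordism relative to the boundary from $W_0\cup M$ to $W_1$. Since $\un\in\cP$, the admissibility conditions can be dropped, and the inclusion $W_0\subset W_0\cup M$ induces a map of skein modules. Define $P^\partial(V)$ to be the composite
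\[ \Sk(W_0;Y,X)\longrightarrow\Sk(W_0\cup M;Y,X)\xrightarrow{P(V)}\Sk(W_1;Y,X). \]

This is invariant under diffeomorphisms and respects disjoint unions. If $V$ is a product then $M$ is a collar, so $P^\partial(V)=\id$. A composite $V_2V_1$, viewed as a bordism out of $W_0\cup M_1\cup M_2$, is $V_1\cup(M_2\times[0,1])$ followed by $V_2$. Applying (P3) with the empty graph in $M_2$ gives $P^\partial(V_2V_1)=P^\partial(V_2)P^\partial(V_1)$. Finally, gluing a product $N\times[0,1]$ to $V$ along the non-free boundary adds only a collar on the free boundary of $N$ to $M$. So $P^\partial$ inherits (P3). The proof of Proposition \ref{prop:path} now gives the extension.

If all of $\partial V=M$ is free, the value is the scalar $P(V)(\emptyset)$, where $\emptyset\in\Sk(M)$ is the empty skein. For a modular category with the stated normalization, this is the Witten--Reshetikhin--Turaev invariant of $(M,V)$, by \cite{Wa,Hai}.
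\end{proof}

\section{Classification of orientation structures}\label{sec:class}

We use the following statement, for $n=3$ and $n=4$.

\medskip
\noindent\textbf{(CH$'$)} \cite[Theorem 3.1.8]{Lu}. \emph{Let $Z$ be a symmetric monoidal functor from $\Bord_{n-1}$ to a symmetric monoidal $(\infty,n)$-category, whose value on the point is $n$-dualizable. Evaluation on the ball identifies the space of extensions of $Z$ to $\Bord_n$ with the space of non-degenerate $\SO(n)$-homotopy fixed $n$-morphisms $Z(S^{n-1})\to\un$. Non-degenerate means that the morphism is the counit of an adjunction between the values of the two hemispheres.}
\medskip

Lurie states this for targets with duals, and with a unit in place of a counit. One obtains the form above by passing to the maximal subcategory with duals and reversing the $n$-morphisms. The reversal does not change $\Bord_n$, relative to $\Bord_{n-1}$.

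By (CH), the fixed point structures in Theorem \ref{thm:class}(1) are the extensions to $\Bord_3$ of the factorization homology theory $Z_0$ of $(\cA,\theta)$.

\subsection{Invariant functors on the sphere}

\begin{lemma}\label{lem:sphere}
Restriction along a disk $\RR^2\subset S^2$ identifies the groupoid of $\SO(3)$-homotopy fixed cocontinuous functors $\int_{S^2}\cA\to\Vect$ with the groupoid of cocontinuous functors $t:\cA\to\Vect$ such that
\begin{equation}\label{eq:trace}
t(\theta_X\ot\id_Y)=t(\id_X\ot\theta_Y)\qquad\text{for all }X,Y.
\end{equation}
\end{lemma}

\begin{proof}
Consider three presheaves on the $\infty$-category of finite disjoint unions of disks:
\[ R(U)=\Emb(U,\RR^2),\qquad Q(U)=\Emb(U,S^2)_{h\SO(3)},\qquad T(U)=\Map_{\LP}(\cA^{\bt\pi_0U},\Vect). \]
Factorization homology over $\Sigma$ is the colimit of $U\mapsto\cA^{\bt\pi_0U}$ weighted by $\Emb(-,\Sigma)$. So the restriction map in question is $\Map(Q,T)\to\Map(R,T)$.

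Let $U$ have $m$ components. By Smale's theorems, $\Diff^+(S^2)\simeq\SO(3)$ and $\Diff_\partial(D^2)$ is contractible. Hence $R(U)$ and $Q(U)$ are the classifying spaces of the groups of diffeomorphisms, fixing the boundary, of spheres with $m+1$ and $m$ holes. On fundamental groups, $R(U)\to Q(U)$ is the homomorphism which caps off the outer hole with a disk.

By the Birman exact sequence \cite[\S4.2]{FM}, this homomorphism is surjective, and its kernel has the following generators. One is the Dehn twist about the outer boundary. The others are the elements $T_\alpha T_\beta^{-1}$, where $\alpha$ and $\beta$ bound disjoint disks in $\RR^2$ which together contain $U$. Let $X$ and $Y$ be the tensor products of the objects in these two disks. Then the generators act by $\theta_{X\ot Y}$ and by $\theta_X\ot\theta_Y^{-1}$, up to inversion. So the kernel acts trivially after applying $t$ if and only if \eqref{eq:trace} holds; the boundary twist is covered by the case $Y=\un$.

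A map of connected spaces which is surjective on $\pi_1$ induces, on maps into a 1-type, the inclusion of those components on which the kernel acts trivially. The presheaf $T$ takes values in 1-types, and a mapping space of presheaves is a limit of mapping spaces of their values. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

(1) The category $\cA$ is 3-dualizable by \cite{BJS}, so (CH$'$) applies. Put $\cH=\int_{S^1\times\RR}\cA$. The hemispheres give $\cA$ as a right and as a left $\cH$-module, and $\int_{S^2}\cA=\cA\bt_\cH\cA$.

Since $\cA$ is dualizable in $\LP$, the left module $\cA$ has an adjoint given by the right module $\cA^\vee$, with counit $\cA^\vee\bt_\cH\cA\to\Vect$ \cite[\S4.6.2]{HA}. A functor $\cA\bt_\cH\cA\to\Vect$ is the same as a module functor $\cA\to\cA^\vee$, and it is a counit if and only if that functor is an equivalence. By Lemma \ref{lem:sphere}, we must therefore find the functors $t$ which satisfy \eqref{eq:trace} and for which the pairing $t(X\ot Y)$ is perfect.

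Choose duals so that $\Hom(X\ot P^*,Y)=\Hom(X,Y\ot P)$. Duality is an equivalence $\cP\simeq\cP^{op}$, and so $\cA^\vee=\Fun(\cP,\Vect)\simeq\cA$. Explicitly, every $t$ has the form $t(P)=\Hom(P^*,L)$ on $\cP$, for a unique $L\in\cA$. For $P,Q\in\cP$ we get
\[ t(P\ot Q)=\Hom(Q^*,L\ot P). \]
The induced functor $\cA\to\cA^\vee\simeq\cA$ is thus $L\ot-$. It is an equivalence if and only if $L$ is invertible.

By cocontinuity it suffices to impose \eqref{eq:trace} on $\cP$. There it says that every $g:Q^*\to L\ot P$ satisfies
\[ (\id_L\ot\theta_P)\circ g=g\circ(\theta_Q)^*=\theta'_{L\ot P}\circ g. \]
The objects $Q^*$ generate $\cA$, so this is the condition in the theorem.

For $L=\un$ the condition reads $\theta'=\theta$. This is the ribbon condition, since naturality for maps out of $\cP$ gives $\theta'_{X^*}=(\theta_X)^*$ for every dualizable $X$. The theory $Z_\cA$ sends the ball to the functor $P\mapsto\Sk(D^3;P)=\Hom(\un,P)$, so it corresponds to $L=\un$. When $\theta'=\theta$, the condition on a general $L$ becomes $\sigma_{X,L}\sigma_{L,X}(\theta_L\ot\id_X)=\id$. Taking $X=\un$ gives $\theta_L=\id$, and then $L$ lies in the M\"uger center. The converse is clear.

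\medskip
(2) The 4-morphisms $Z_\cA(S^3)\to\un$ are the linear forms $\tau$ on $\Sk(S^3)$. They form a set, on which the connected group $\SO(4)$ acts trivially. By \cite[Corollary 3.2]{CGP}, they are the modified traces on $\cP$.

The two hemispheres of $S^3$ give a functor $t:F(S^2)\to\Vect$ and an object $b\in F(S^2)$. On a single point labelled by $P\in\cP$ we have $t(P)=\Hom(\un,P)$ and $b(P)=\Hom(P,\un)$. The form $\tau:t(b)\to\K$ is a counit if and only if the induced map
\[ \Hom(X,b\ot E)\longrightarrow\Hom(t(X),E) \]
is bijective for all $X\in F(S^2)$ and all vector spaces $E$. Both sides take colimits in $X$ to limits, so it suffices to take $X=P$. The map is then $\Hom(P,\un)\ot E\to\Hom(\Hom(\un,P),E)$. It is bijective for all $E$ if and only if $\tau$ gives a perfect pairing of finite-dimensional spaces between $\Hom(P,\un)$ and $\Hom(\un,P)$. This is the non-degeneracy of the modified trace. \qed

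\begin{remark}
Let $\cA$ be a finite ribbon category with simple unit and separable M\"uger center, over an algebraically closed field. It is 4-dualizable by \cite{De}. It has a non-degenerate modified trace if and only if it is unimodular \cite{GKP}. So, assuming (CH$'$), its skein theory extends to $\Bord_4$ exactly when it is unimodular.
\end{remark}

\section{The derived theory}\label{sec:derived}

Let $D_{\ge0}(\K)$ be the $\infty$-category of connective complexes, and let $\cS$ be the $\infty$-category of presentable $D_{\ge0}(\K)$-modules. Passing to discrete objects is a symmetric monoidal, colimit preserving functor $\tau_0:\cS\to\LP$. So is stabilization, from $\cS$ to presentable dg categories. Both induce functors of Morita categories, and both commute with the construction of Theorem \ref{thm:fh}. It is thus enough to build a theory over $\cS$ which $\tau_0$ sends to $Z_\cA$.

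An object is \emph{compact projective} if maps out of it preserve sifted colimits. An object of $\cS$ generated by compact projectives is the category of linear presheaves on them, and so is dualizable.

\subsection{Dualizability}

Let $\cD=D_{\ge0}(\cA)$, the category of linear presheaves on $\cP$ with values in $D_{\ge0}(\K)$. Its stabilization is $D(\cA)$.

\begin{lemma}
The category $\cD$ is an oriented 2-disk algebra in $\cS$, with $\tau_0\cD=\cA$ as balanced braided tensor categories. The objects of $\cP$ are dualizable in $\cD$.
\end{lemma}

\begin{proof}
Let $\cR$ be the essentially small ribbon category of dualizable objects of $\cA$. Presheaves on $\cR$ form an oriented 2-disk algebra under Day convolution. Restriction to $\cP$ exhibits $\cD$ as a localization of it. For a presheaf $\Phi$ and for $X\in\cR$, $P\in\cP$, we have $(\Phi\ot X)(P)=\Phi(P\ot X^*)$, and $P\ot X^*\in\cP$. So the maps inverted by the localization are stable under tensor products, and the algebra structure descends \cite[Proposition 2.2.1.9]{HA}. The localization is monoidal, so it preserves duals. On discrete objects it is the cocontinuous extension of the balanced braided inclusion $\cR\to\cA$.
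\end{proof}

The next lemma transcribes the argument of \cite[\S\S4--5]{BJS} to $\cS$.

\begin{lemma}\label{lem:cprigid}
Let $\cH$ be an algebra in $\cS$ generated by compact projectives with left and right duals. Let $\cM$ and $\cN$ be right and left $\cH$-modules generated by compact projectives. Then $\cN$ is dualizable over $\cH$. The functor $\cM\bt\cN\to\cM\bt_\cH\cN$ preserves compact projectives, and its image generates.
\end{lemma}

\begin{proof}
Tensoring with a dualizable object preserves compact projectives. So the multiplication $\mu:\cH^e\to\cH$ has a cocontinuous right adjoint $\mu^R$. The lax $\cH^e$-linear structure of $\mu^R$ is invertible on dualizable objects, and hence on all objects. Also $\mu^R$ is conservative, since $\mu$ is essentially surjective. By the Barr--Beck theorem, $\cH$ is the category of modules over an algebra in $\cH^e$, and so it is dualizable over $\cH^e$ \cite[\S4.8]{HA}. For such an algebra, every module which is dualizable in $\cS$ is dualizable over $\cH$ \cite[\S4.6.4]{HA}.

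The functor $\cM\bt\cN\to\cM\bt_\cH\cN$ is obtained from $\mu$ by tensoring over $\cH^e$. So it too has a cocontinuous right adjoint, and it preserves compact projectives. Its image generates, by the bar construction.
\end{proof}

Apply the lemma to $\cD^e$. It shows that $\cD$ is dualizable over $\cD^e$, and that
\[ \cH=\int_{S^1\times\RR}\cD=\cD\bt_{\cD^e}\cD \]
is generated by the images of the objects $P\bt Q$, which are compact projective. These images are also dualizable, because the inclusion of two radial strips in the annulus is monoidal for stacking along $\RR$. So the lemma applies to $\cH$ as well.

We conclude that $\cD$ is dualizable in $\cS$, over $\cD^e$, and over $\cH$. By \cite[Theorem 1.2]{BJSS}, these three conditions say that $\cD$ is 3-dualizable; see also \cite{BV,SSS}. We also conclude that
\[ \cC=\int_{S^2}\cD=\cD\bt_\cH\cD \]
is generated by the images of the objects $P\bt Q$, and that these are compact projective.

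\subsection{Proof of Theorem \ref{thm:derived}}

A morphism $\cC\to D_{\ge0}(\K)$ in $\cS$ is the same as a linear functor on the compact projectives of $\cC$. Hence $\tau_0$ identifies the morphisms that take discrete values on compact projectives with the cocontinuous functors $\tau_0\cC\to\Vect$. This identification is equivariant for all automorphisms of $\cC$, since they preserve compact projectives.

Now $\tau_0\cC=\int_{S^2}\cA$, and $Z_\cA(D^3)$ is an $\SO(3)$-homotopy fixed functor on it. It therefore lifts to an $\SO(3)$-homotopy fixed morphism $\varepsilon:\cC\to D_{\ge0}(\K)$. The induced pairing on $\cD$ is
\[ P\bt Q\longmapsto\Hom_\cA(\un,P\ot Q)=\Hom_\cP(Q^*,P), \]
placed in degree zero. Under the duality $\cP\simeq\cP^{op}$, this is the canonical pairing between presheaves on $\cP$ and presheaves on $\cP^{op}$, so it is perfect. As in the proof of Theorem \ref{thm:class}(1), it follows that $\varepsilon$ is non-degenerate.

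By (CH$'$), $\varepsilon$ extends the factorization homology theory of $\cD$ to $\Bord_3$. Applying $\tau_0$ gives an extension of $Z_0$ whose value on the ball is $Z_\cA(D^3)$. By (CH$'$) again, that extension is $Z_\cA$. So the value on a closed 3-manifold $M$ is a connective complex with $H_0=\Sk(M)$. It carries an action of $\Diff^+(M)$, since $B\Diff^+(M)$ maps to the space of 3-morphisms of $\Bord_3$. Stabilizing gives $Z^{\mathrm{der}}_\cA$. \qed

\end{document}
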